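\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\vol}{vol}
\newcommand{\hG}{\widehat G}\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}
\newcommand{\bA}{\mathbb A}\newcommand{\bF}{\mathbb F}\newcommand{\bZ}{\mathbb Z}
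\newcommand{\fc}{\mathfrak c}\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}

\title{Supercuspidal $L$-packets over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G$ be an unramified reductive group over a local field of characteristic $p$. We prove that the fibre of the Genestier--Lafforgue parameterization over any irreducible parameter contains exactly one representation that is generic for a given Whittaker datum, and that the whole fibre is in canonical bijection with the irreducible representations of the centralizer modulo the centre. There is no restriction on $p$ and no hypothesis on the trace formula.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textbf{Context.} Let $G$ be a reductive group over a local field $F$ of characteristic $p$. Genestier--Lafforgue \cite{GLa} and Fargues--Scholze \cite{FS} attach a semisimple parameter $\mathcal L^{ss}(\pi):W_F\to{}^LG(\mathbb C)$ to each irreducible smooth representation $\pi$ of $G(F)$. Let $\tau$ be an \emph{irreducible} parameter, that is, one contained in no proper parabolic subgroup. Its fibre $\Pi_\tau$ consists of supercuspidal representations. Let $S_\tau\subset\hG$ be the centralizer of $\tau$, and put $\overline S_\tau=S_\tau/Z(\hG)^{W_F}$. For quasi-split $G$, the conjectures of Langlands and Shahidi predict that $\Pi_\tau$ is indexed by $\Irr(\overline S_\tau)$ and has exactly one generic member.

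For $\mathrm{GL}_n$ this follows from \cite{LRS}. Beuzart-Plessis, Harris and Thorne \cite[Theorem 1.1]{BHT} show that $\Pi_\tau$ has a generic member when $G$ is unramified and semisimple, under two conditions: $p$ does not divide the order of the Weyl group, and the twisted trace formula can be stabilized over function fields. Under tameness assumptions, Cotner and Feng \cite{CF} compare $\mathcal L^{ss}$ with Kaletha's explicit parameterization, and deduce that $\tau$ agrees on inertia with a parameter in the image. Over $p$-adic fields, Fu \cite{Fu} and Kazhdan--Varshavsky \cite{KV} study the stability properties of a fibre, without determining its size.

\textbf{Results of this paper.} We remove both conditions of \cite{BHT} and determine the fibre. The spectral action of \cite{FS} attaches a functor $T_\xi$ to each representation $\xi$ of $S_\tau$ (see \S\ref{ss:hecke}).

\begin{theorem}\label{main}
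Let $G$ be an unramified reductive group over a local field $F$ of any characteristic $p>0$. Fix a Whittaker datum $\psi$, and let $\tau$ be an irreducible parameter.
\begin{enumerate}
\item There is exactly one $\psi$-generic irreducible representation $\pi_\tau$ with $\mathcal L^{ss}(\pi_\tau)=\tau$. It is supercuspidal.
\item For $\xi\in\Irr(\overline S_\tau)$, the complex $T_\xi\pi_\tau$ is an irreducible representation in degree $0$. The map $\xi\mapsto T_\xi\pi_\tau$ is a bijection $\Irr(\overline S_\tau)\to\Pi_\tau$.
\end{enumerate}
\end{theorem}

This covers, for example, $E_8$ in characteristic $2$. The proof uses no classification of supercuspidal representations. We do not treat ramified groups or $p$-adic fields, and we do not describe the packets of parameters with non-trivial monodromy.

\textbf{Methods.} For existence we follow the plan of \cite{BHKT,BHT}: potential automorphy, then cyclic descent, keeping track of Whittaker models. We make the global parameter Steinberg at an auxiliary place. Only regular elliptic terms then occur in the trace formula, and no endoscopic ones; this device is due to Kottwitz and Labesse \cite{Lab}. Multiplicity one for such parameters comes from Taylor's Ihara avoidance \cite{Tay} and from the specialization method of Gaitsgory--Raskin \cite{GR}, in a form valid for all $p$. In place of the types of \cite{BHT}, we prove that the twisted character near the identity of a maximally split torus computes the trace on Whittaker coinvariants. In characteristic $0$, results of this kind go back to Rodier \cite{Rod}, Konno and Varma \cite{Va}.

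The fibre is determined by a second induction, on the size of the image of $\tau$. Suppose the theorem known for $\tau|_{W_E}$, with $E/F$ cyclic. Li-Huerta's Igusa stacks \cite{LH26} then show that the Galois action on the local component of an automorphic representation depends only on $\tau$. So every globalization gives the same character $\Theta_\tau$ of $G(F)$, up to a scalar. We compute its norm by base change, much as in \cite{AC}. Comparison with Fu's averaging operator then gives the theorem. Characters are not known to be locally integrable in small characteristic, and Proposition \ref{poisson} is our substitute.

\textbf{Structure of this paper.} We recall what we need about parameters in \S\ref{s:review}. Local harmonic analysis is in \S\ref{s:char} and the trace formula in \S\ref{s:trace}. The starting point of the descent is prepared in \S\S\ref{s:mult}--\ref{s:glob}. We study Hecke operators in \S\ref{s:hecke} and prove Theorem \ref{main} in \S\ref{s:descent}.

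\subsection{Notation}
An unramified group is defined over the residue field $\bF_q$ of $F$, hence over every global field containing $\bF_q$. We fix a Borel subgroup $B=TU$ over $\bF_q$, with maximal split torus $A\subset T$. Unless we say otherwise, \emph{$G$ is semisimple and simply connected}, so $\hG$ is adjoint. We form ${}^LG$ with the Galois group of the splitting field, and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $\ch:G\to\fc$ be the adjoint quotient. For elements of $G$, \emph{regular} means strongly regular semisimple, except in the phrase ``regular unipotent''. \emph{Elliptic} means regular with anisotropic centralizer.

\section{Review of Galois parameters}\label{s:review}

\subsection{Global parameters}
Let $K$ be a global function field. V.~Lafforgue \cite{Laf} decomposes the cusp forms into subspaces $\cA_{0,\rho}$ indexed by semisimple parameters $\rho$. Call $\rho$ \emph{dense} if the Zariski closure of its image contains $\hG$. Since $\hG$ has trivial centre, a dense $\rho$ is determined by its Frobenius classes at the places that split in any given finite Galois extension \cite[Proposition 6.4]{BHKT}.

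If $\rho$ is irreducible, then $\Ad\rho$ is pure of weight $0$ by L.~Lafforgue \cite{LL}. If $\rho$ is dense, it follows from Deligne's bounds that $H^1(\pi_1(X^\circ),\Ad\rho)=0$ on any open curve $X^\circ$ where $\rho$ is unramified. Hence the excursion operators act on $\cA_{0,\rho}$ by scalars.

For split $G$, call a residual parameter $\bar\rho$ \emph{large} if its image lies between the image of $\hG_{sc}(\bF_\ell)$ and $\hG(\bF_\ell)$.

\begin{lemma}\label{noneis}
Let $J\subset G(\bA_K)$ be compact open. Let $\mathbb T$ be the spherical Hecke algebra at almost all the places that split in a given finite Galois extension splitting $G$. If $\rho$ is dense, some $h\in\mathbb T$ acts on $C_c(G(K)\backslash G(\bA_K)/J)$ as the projector onto $\cA_{0,\rho}^J$. If $\ell$ is large and $\bar\rho$ is large, the localization at $\bar\rho$ of the $\overline\bZ_\ell$-valued functions in this space consists of cusp forms.
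\end{lemma}
\begin{proof}
The cusp forms have a complement spanned by the pseudo-Eisenstein series of finitely many cuspidal data on proper Levi subgroups. On these $\mathbb T$ acts through finite homomorphisms to the coordinate rings, over $\overline\bZ_\ell$, of tori of unramified characters. So every prime containing the annihilator of the complement is the eigensystem of a parameter in a proper Levi subgroup. The eigensystems of $\rho$ and $\bar\rho$ are not of this kind; for $\bar\rho$, apply Brauer--Nesbitt to $\Ad\bar\rho$. Finally, $\mathbb T$ acts semisimply on the finite-dimensional space of cusp forms.
\end{proof}

\subsection{Local parameters}
The two constructions of $\mathcal L^{ss}$ agree \cite{LH23} and are independent of $\ell$ \cite{Sc}. They are compatible with global parameters, parabolic induction, twisting, central characters, and homomorphisms that induce an isomorphism of adjoint groups \cite{GLa,FS}. We also use the following result of Eteve \cite{Et}; see also \cite{CF}.

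\begin{theorem}\label{eteve}
Let $G$ be split and let $\pi$ have depth zero. Then $\mathcal L^{ss}(\pi)$ is tame, and its restriction to inertia is given by the Deligne--Lusztig series of the depth zero types of $\pi$.
\end{theorem}

So a depth zero representation with unramified parameter is unipotent. For large $q$ there are also supercuspidal representations with irreducible parameter: take an unramified elliptic torus and a strongly regular character.

\subsection{Hecke operators}\label{ss:hecke}
In this subsection $G$ is unramified reductive. Let $\Bun_G$ be the stack of bundles on the Fargues--Fontaine curve, and $i$ the inclusion of the open stratum $[*/G(F)]$. We regard representations as sheaves through $i_!$. Each representation $V$ of $\hG$ gives a Hecke operator $T_V$. These extend to an action of perfect complexes on the stack $\mathrm{Par}$ of parameters \cite[IX.2, X.1]{FS}.

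Suppose that $\tau$ has finite image modulo $Z(\hG)$ and that $S_\tau^\circ$ is a torus. Let $\hO$ be the completed local ring of $S_\tau^\circ$ at $1$, and $R=\hO^{S_\tau}$. We have $H^2(W_F,\Ad\tau)=0$ and $H^1(W_F,\Ad\tau)=\mathrm{Lie}\,S_\tau$. By Luna's slice theorem, $R$ is the completed local ring of the coarse moduli space at $\tau$, and the unramified twists of $\tau$ by $S_\tau^\circ$ identify $\mathrm{Par}\times\Spec R$ with $[\Spec\hO/S_\tau]$.

So, after base change to $R$, every representation $\xi$ of $S_\tau$ gives a functor $T_\xi$. It is monoidal in $\xi$ and adjoint to $T_{\xi^*}$. It is cut out of some $T_V$ by an $R$-linear combination of \emph{elementary maps}, meaning composites of morphisms of representations, fusion isomorphisms and elements of $W_F^I$.

Let $V$ be trivial on $Z(\hG)$. We use three facts from \cite[IX.6, X.2]{FS}.
\begin{itemize}
\item[(H1)] If $\tau$ is irreducible and $\pi\in\Pi_\tau$, then $T_V\pi$ is a finite sum of shifts of members of $\Pi_\tau$.
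\item[(H2)] $T_V$ commutes with restriction to $G_{sc}(F)$.
\item[(H3)] $T_V$ commutes with twisting by a character $\chi$ of $(G/G_{der})(F)$. On elementary maps the twist acts by translating $\mathrm{Par}$ by the parameter of $\chi$.
\end{itemize}
Here (H2) is proper base change, and (H3) is the projection formula together with the case of tori.

\section{Characters and Whittaker models}\label{s:char}

Let $E/F$ be cyclic of degree $d$, with generator $\theta$ and ramification index $e\in\{1,d\}$. We allow $E=F$. Put $N\delta=\delta\theta(\delta)\cdots\theta^{d-1}(\delta)$. We call $f\in C_c^\infty(G(F))$ a \emph{transfer} of $\tilde f\in C_c^\infty(G(E))$ if $\ch_*(f\,dg)=(\ch N)_*(\tilde f\,dg)$ on the regular part of $\fc(F)$. Equivalently, their stable orbital integrals $SO_c$ agree \cite[\S3.1]{BHT}. Both maps are submersive over the regular part. So a function supported on elements of regular norm has a transfer, and a function supported on regular norms is a transfer.

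A \emph{$\theta$-representation} is a representation $V$ of $G(E)\rtimes\langle\theta\rangle$ of finite length. Its character $\Theta_V(\delta)$ at $\delta\theta$ is a locally constant function where $N\delta$ is regular \cite{HL}.

\subsection{The norm near the identity}

\begin{lemma}\label{nu}
There is an analytic map $\nu$ from a neighbourhood of $1$ in $G(E)$ to $G(F)$ with $\nu(1)=1$, $d\nu=\Tr_{E/F}$ and $\ch\nu=\ch N$. In particular, every function supported near $1\in G(F)$ is a transfer.
\end{lemma}
\begin{proof}
Since $F$ has $p$-cohomological dimension $1$, the character $\Gamma_F\to\bZ/d$ lifts to a character $n:\Gamma_F\to\varprojlim_k\bZ/dp^k$. Let $D$ be the ring of an infinitesimal neighbourhood of $1$ in $\mathrm{Res}_{E/F}G$, and $g\in G(E\otimes D)$ the tautological point. Then $Ng$ has $p$-power order, so $\sigma\mapsto g\,\theta(g)\cdots\theta^{n(\sigma)-1}(g)$ is a continuous cocycle. Its values lie in the kernel of $G(F^s\otimes D)\to G(F^s)$, an iterated extension of vector groups. It therefore equals $x^{-1}\sigma(x)$, with $x$ in this kernel chosen compatibly as $D$ grows.

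The element $x\,Ng\,x^{-1}$ is Galois invariant and agrees with $Ng$ to first order. It is thus a formal solution of $\ch\nu=\ch N$ with the required $1$-jet. Artin approximation gives a convergent one.
\end{proof}

\begin{lemma}\label{depth}
For each $r$ there is an $r'$ with the following property. Let $V$ be a semisimple admissible representation of $G(F)$. Suppose that $\tr(f\mid V)=0$ whenever $f$ is a transfer of a function that kills all representations of $G(E)$ of depth $\le r$. Then $V$ has depth $\le r'$, and hence finite length.
\end{lemma}
\begin{proof}
In this proof we index all Moy--Prasad filtrations \cite{MP} by the valuation of $F$. The depth $d_y(X)$ of $X\in\fg^*(E)$ is a concave Lipschitz function of the point $y$ of the building $\cB(E)$.

Fix a large $C$, and let $\pi\subset V$ have depth $s$, large compared with $C$ and $r$. For some $x$ in a fixed closed alcove, $\pi$ contains a character $\kappa$ of $G(F)_{x,s-C}/G(F)_{x,s+}$. It is represented by an $X\in\fg^*(F)$ with $d_x(X)\ge-s$. Then $d_y(X)\le-s$ on all of $\cB(F)$. Otherwise concavity would give $y$ near $x$ with $\kappa$ trivial on $G(F)_{y,s}$, and $\pi$ would have depth less than $s$.

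Let $\varpi$ be a uniformizer of $F$, and choose $a\ge0$ with $\Tr(\varpi^{-a}\cO_E)=\cO_F$. Let $\tilde J\subset G(E)$ be the congruence subgroup with lattice $\varpi^{-a}\cO_E\otimes\fg(F)_{x,s-C}$. It contains $G(E)_{x,s-C+1}$. As $s$ is large, $\nu$ carries Haar measure on $\tilde J$ to Haar measure on $G(F)_{x,s-C}$, and $\kappa\nu=\kappa\Tr$. So the idempotent of $\kappa$ is a transfer of that of $\kappa\Tr$. It has positive trace on $V$, so $\kappa\Tr$ occurs in a representation of depth $\le r$. Hence $\kappa\Tr$ is trivial on $G(E)_{x,s-C+1}\cap G(E)_{z,r+}$ for some $z$.

Write $X=\sum X_\beta$ along an apartment through $x$ and $z$, allowing $\beta=0$. For each $\beta$, either $d_x(X_\beta)\ge-s+C-O(1)$, or else $d_z(X_\beta)\ge-r-O(1)$ and then $\beta(z-x)>0$. Move from $x$ a small multiple of $C$ in a direction on which all roots of the second kind are positive. This gives a point $y$ with $d_y(X)\ge-s+\epsilon C-O(1)$, where $\epsilon>0$ depends only on the root system. The set of such $y$ is convex and $\theta$-stable, so it contains a fixed point. Fixed points lie at bounded distance from $\cB(F)$ \cite{Rou}. This is a contradiction for large $C$.
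\end{proof}

\subsection{Resolutions}
From now on filtrations are indexed by the valuation of $E$. Let $V$ be a $\theta$-representation and $r$ a large integer. For a facet $\sigma$ of $\cB=\cB(E)$, let $G_\sigma$ be its stabilizer, and put $U_\sigma=U(E)\cap G_\sigma$ and $V_\sigma=V^{G(E)_{\sigma,r+}}$. The chain complex $C_*(\cB)$ of this coefficient system resolves $V$ \cite{SS}. For a finite convex subcomplex $\Sigma$, the complex $C_*(\Sigma)$ resolves $\sum_{x\in\Sigma}V_x$ \cite{MS}.

Suppose that $N\delta$ is regular and that $\delta\theta$ fixes a point. Elements near $\delta\theta$ are conjugate, by small elements, to small central perturbations of it in its centralizer. So for large balls $\Sigma$ around that point,
\begin{equation}\label{lef}
\Theta_V(\delta)=\sum_{\sigma\subset\Sigma,\ \delta\theta\sigma=\sigma}\epsilon(\sigma)\tr(\delta\theta\mid V_\sigma),\qquad\epsilon(\sigma)=(-1)^{\dim\sigma^{\delta\theta}}.
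\end{equation}

\begin{lemma}\label{ep}
There is a function $\tilde f_V$ with $\tr(\tilde f_V\theta\mid V')=\sum_j(-1)^j\tr(\theta\mid\Ext^j(V,V'))$ for all $\theta$-representations $V'$. Its twisted orbital integral at $\delta$ is $\overline{\Theta_V(\delta)}$ if $N\delta$ is elliptic, and $0$ if $N\delta$ is regular but not elliptic.
\end{lemma}
\begin{proof}
Compact tori are given volume $1$. Take
\[\tilde f_V(g)=\sum_\sigma\epsilon(\sigma)\vol(G_\sigma)^{-1}1_{G_\sigma}(g)\,\overline{\tr(g\theta\mid V_\sigma)},\]
summed over the $\theta$-stable faces of a $\theta$-stable alcove. The resolution gives the first claim. The orbital integral is the conjugate of the sum \eqref{lef}, taken over all stable facets modulo the centralizer, which acts cocompactly on them. This settles the elliptic case. If the centralizer has split rank $k>0$, the sum over a ball of radius $\varrho$ is the orbital integral times a quantity of order $\varrho^k$, plus $O(\varrho^{k-1})$. It is eventually constant, so the orbital integral vanishes.
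\end{proof}

Let $\mathfrak v$ be the quotient of $U$ by the non-simple root groups. Then $\mathfrak v(F)=\prod_iF_i$, with one unramified extension $F_i$ for each relative simple root, and there is a trace map $\Tr:U(E)\to\mathfrak v(F)$. A character $\psi$ of $\mathfrak v(F)$ is \emph{generic} if it is non-trivial on each $F_i$. Put $\Wh_\psi V=V_{U(E),\psi\Tr}$. The generic characters form a torsor under $T_{ad}(F)$. Let $\overline{\Wh}(V)$ be the average of $\tr(\theta\mid\Wh_\psi V)$ over the compact group $T_{ad}(F)/T(F)$.

For $\sigma$ in the standard apartment, let $C(\sigma)$ be the alcove entered by moving slightly from $\sigma$ in a strictly dominant direction. It is determined by the integers $\lfloor\beta(\sigma)\rfloor$ for $\beta>0$, and so are the groups $U_\sigma$ and $U_\sigma G(E)_{\sigma,r+}$. The points $x$ with $\psi\Tr$ trivial on $U(E)\cap G(E)_{x,r+}$ form a closed antidominant cone. Let $x_\psi$ be its vertex.

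\begin{lemma}\label{cancel}
For a $\theta$-stable alcove $C$, the sum of $\epsilon(\sigma)\tr(\theta\mid V_\sigma^{U_C,\psi\Tr})$ over the $\theta$-stable $\sigma$ with $C(\sigma)=C$ is $\tr(\theta\mid\Wh_\psi V)$ if $C=C(x_\psi)$, and $0$ otherwise.
\end{lemma}
\begin{proof}
Taking coinvariants in $C_*(\cB)$ resolves $\Wh_\psi V$ by $\bigoplus_\sigma V_\sigma^{U_\sigma,\psi\Tr}$, where $\sigma$ runs over the cone. Filter by $\sum_{\beta>0}\lfloor\beta(\sigma)\rfloor$. The graded complex is a sum over alcoves $C$. The summand for $C$ has constant coefficients, so it computes the Borel--Moore homology of the set $Q_C$ of points $x$ of the cone with $C(x)=C$.

If $C=C(x_\psi)$ then $Q_C=\{x_\psi\}$. Otherwise each ray from $x_\psi$ meets $Q_C$ in a half-open interval or not at all, and the homology vanishes.
\end{proof}

We need a second truncation. Let $o$ be the standard hyperspecial vertex. A vertex $x=go$ gives a norm $\|v\|_x=\|g^{-1}v\|$ on the Weyl module of each fundamental weight $\omega$. Logarithms are normalized by the valuation of $E$. For dominant $\lambda\in X_*(A)$, write $x\le\lambda$ if $\log(\|v\|_x/\|v\|_o)\le\langle\omega,\lambda\rangle$ for all $\omega$ and $v$. Let $\Sigma_\lambda$ be the union of the closed alcoves with a vertex $x\le\lambda$.

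\begin{lemma}\label{shell}
If $\delta\in T(\cO_E)$ has regular norm, \eqref{lef} holds with $\Sigma=\Sigma_\lambda$ for $\lambda$ sufficiently regular.
\end{lemma}
\begin{proof}
The cancellation is of the kind used in \cite{BKV}. Let $C_0$ be the standard alcove and $I_n$ the $n$-th congruence subgroup of its Iwahori subgroup. Assign each facet to the alcove $C$ containing it that is nearest to $C_0$, and filter $C_*(\cB)^{I_n}$ by the length of $C$. The facets assigned to $C$ are the faces $\sigma_J$ cut out by sets $J$ of simple affine roots of $C$ that are positive on $C_0$.

For all but finitely many $C$, one of these roots $a$ is very large on $C_0$, because a positive combination of the simple affine roots is constant. Then $(I_n\cap G_C)G(E)_{\sigma_J,r+}$ does not change when $a$ is added to $J$. So the graded piece of $C$ is acyclic. Since $\Sigma_\lambda$ is closed for the Bruhat order, $C_*(\Sigma_\lambda)^{I_n}$ resolves $V^{I_n}$ for large $\lambda$.
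\end{proof}

Let $\Omega$ be the set of conjugates of the fundamental weights under the relative Weyl group $W(A)$, taken up to restriction to $A$. For $\omega\in\Omega$, let $\lambda_\omega$ be the pairing of $\lambda$ with its dominant conjugate. Put $b_\omega(x)=\log\|e_\omega\|_x$, where $e_\omega$ is the extremal vector; if several weights have the same restriction we take the maximum. If $x$ stays at bounded distance from $X_*(A)_{\mathbb R}$ and $\lambda$ is sufficiently regular, then
\begin{equation}\label{extremal}
x\le\lambda\iff b_\omega(x)\le\lambda_\omega\ \text{ for all }\omega\in\Omega.
\end{equation}
Indeed, suppose that $x$ is near a cocharacter with dominant conjugate $\mu$, and that the right side holds. Then $\mu\le\lambda+O(1)$. If the inequality for the fundamental weight of $\alpha$ is nearly sharp, then $\langle\alpha,\mu\rangle$ is large, and the other weights of that module are far from violating it.

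Suppose that $Y\in\bZ^\Omega$ is at bounded distance from $(\lambda_\omega)$. The inequalities $\langle\omega,\mu\rangle\le Y_\omega$ then define a unimodular lattice polytope in $X_*(A)_{\mathbb R}$, because $G$ is simply connected. Its number of lattice points is a polynomial $P(Y)$ of degree $\dim A$, invariant under translation.

\subsection{The limit formula}
We have $T(F)=\prod F_i^\times$. Put $\gamma_m=(1+\varpi^ma_i)_i$, with $(a_i)$ fixed and generic. For large $m$ we have $\val(\beta(\gamma_m)-1)=c_\beta m+\text{const}$, where $c_\beta$ is the largest power of $p$ dividing $\beta$ in $X^*(T)$. Choose $t_m\in T(E)$ with $Nt_m=\gamma_m$ and $t_m=1+O(\varpi^m)$. Let $D$ be the Weyl discriminant.

\begin{theorem}\label{limit}
As $m\to\infty$ through the multiples of a suitable integer,
\[|D(\gamma_m)|^{1/2}\,\Theta_V(t_m)\longrightarrow|W(A)|\cdot\overline{\Wh}(V).\]
\end{theorem}
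\begin{proof}
The first two steps are modelled on Arthur's treatment of unipotent weighted orbital integrals \cite{Art}. Write $t=t_m$ and $\gamma=\gamma_m$.

\emph{Step 1.} Every facet is $n\sigma$, with $n\in U(E)$ and $\sigma$ in the standard apartment. Define $u$ by $n^{-1}t\theta n=tu\theta$. The map $n\mapsto u$ is a bijection of $U(E)$ with Jacobian $|D(\gamma)|^{1/2}$. The facet $n\sigma$ is stable under $t\theta$ exactly when $\theta\sigma=\sigma$ and $u\in U_\sigma$. For large $m$, Lemma \ref{shell} gives
\[|D(\gamma)|^{1/2}\Theta_V(t)=\sum_\sigma\frac{\epsilon(\sigma)}{\vol U_\sigma}\int_{U_\sigma}\tr(u\theta\mid V_\sigma)\,N_\lambda(n\sigma)\,du.\]
Here $\sigma$ runs over the $\theta$-stable facets modulo $\varpi^{X_*(A)}$, and $N_\lambda(n\sigma)$ counts the $\mu\in X_*(A)$ with $\varpi^\mu n\sigma\subset\Sigma_\lambda$.

By \eqref{extremal}, these $\mu$ form a union of polytopes, one for each vertex $x$ of the type of $o$ in the star of $\sigma$. The polytope of $x$ has $Y_\omega=\lfloor(\lambda_\omega-b_\omega(nx))/e\rfloor$. By inclusion--exclusion, $N_\lambda$ is a polynomial in $\lambda\in eX_*(A)$. The left side does not depend on $\lambda$, so we may substitute any $\lambda\in eX_*(A)$ in this polynomial. We take $\lambda=em\eta$, where $\langle\alpha,\eta\rangle=c_\alpha$ for simple $\alpha$.

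\emph{Step 2.} Let $z=\Tr u$ and $y_i=\val_F(z_i)$, and regard $y$ as a coweight. Fix a small $\varepsilon>0$. The $u$ with some $y_i>\varepsilon m$ have exponentially small measure, and $b_\omega(nx)=O(m)$ for them. So they do not affect the limit.

For the other $u$, the element $n^{-1}\gamma n=(tu\theta)^d$ is very close to a regular unipotent element of $U$, with simple root coordinates close to $z$. That element lies in no Borel subgroup except $B$. By the \L ojasiewicz inequality, every Borel subgroup containing $n^{-1}\gamma n$ is then very close to $B$. Thus for dominant $\omega$, the vector $n^{-1}e_{w\omega}$ is a scalar $k_{w\omega}$ times a vector very close to $e_\omega$.

Let $\omega$ be the fundamental weight of $\alpha$, with reflection $s$. The plane spanned by $n^{-1}e_{w\omega}$ and $n^{-1}e_{ws\omega}$ is close to that of $e_\omega$ and $e_{s\omega}$. On it $n^{-1}\gamma n$ has a matrix close to $\left(\begin{smallmatrix}1&z_\alpha\\0&1\end{smallmatrix}\right)$, with eigenvalue ratio $w\alpha(\gamma)$. Taking the exterior product of the two eigenvectors gives
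\[|k_{w\omega}\,k_{ws\omega}|\cdot|w\alpha(\gamma)-1|=|k_{w(2\omega-\alpha)}|\cdot|z_\alpha|.\]
Induction on the length of $w$ yields
\[b_{w\omega}(nx)=b_\omega(x)+e\langle\omega-w\omega,\,m\eta-y\rangle+\text{const}.\]
All the $b_\omega(x)$ with $\omega$ dominant are least when $x$ is the vertex of $C(\sigma)$. So the polytope of this vertex contains the others. With our $\lambda$, the terms in $m$ amount to a translation. Hence $N_\lambda(n\sigma)=P_{C(\sigma)}(y)$, where $P_C$ is a polynomial of degree at most $\dim A$ whose part of degree $\dim A$ does not depend on $C$. The limit therefore exists and equals
\[\sum_C\frac1{\vol U_C}\int_{U_C}\ \sum_{C(\sigma)=C}\epsilon(\sigma)\tr(u\theta\mid V_\sigma)\,P_C(y)\,du.\]

\emph{Step 3.} Expand $P_C(y)$ in characters of the lattice $\Tr U_C\subset\mathfrak v(F)$. Each of them extends to a generic character $\psi^{-1}$. By Lemma \ref{cancel}, only those with $C=C(x_\psi)$ contribute, and they contribute $\tr(\theta\mid\Wh_\psi V)$ times the Fourier coefficient.

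Such a character is non-trivial on every factor of the lattice. So its Fourier coefficient sees only the monomial $\prod_iy_i$ of $P_C$. The contributing pairs are permuted transitively by $T_{ad}(F)$, and all have the same coefficient. Hence the limit is $c\,\overline{\Wh}(V)$, with $c$ independent of $V$. For the principal series of the trivial character, $\overline{\Wh}=1$ and the limit is $|W(A)|$, by \cite[Proposition 8.2]{BHT}. So $c=|W(A)|$.
\end{proof}

If $E=F^d$ is split, the twisted character of $\pi^{\otimes d}$ is the character of $\pi$ at the norm. So Lemma \ref{depth} and Theorem \ref{limit} hold in that case too.

\section{The trace formula}\label{s:trace}

Let $L/K$ be a cyclic extension of global fields, possibly trivial, with generator $\theta$.

\subsection{Comparison of traces}

\begin{lemma}\label{geom}
Let $\tilde f=\otimes\tilde f_w$ be a test function on $G(\bA_L)$ whose operator has image in the cusp forms. Suppose that one component is supported on elements with elliptic norm. Suppose also that, at a place $u$ split in $L$, its orbital integrals are constant on stable classes and vanish on non-elliptic ones. Then
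\[\tr(\tilde f\theta)=\sum_ca_c\prod_wSO_c(\tilde f_w),\]
where $c$ runs over the points of $\fc(K)$ that are elliptic at $u$, and $a_c>0$ does not depend on $L$.
\end{lemma}
\begin{proof}
Integrating the kernel gives the simple trace formula of Deligne--Kazhdan. It is a sum over twisted classes with elliptic norm $c$, each weighted by the covolume of the torus $T_c$.

The elements of norm $c$ form a homogeneous space under $\mathrm{Res}_{L/K}G$, with stabilizer $T_c$. This group has trivial $H^1$ over $K$ and over each $K_w$, by Harder and Bruhat--Tits. So over each of these fields the space has a point if and only if its class in $H^2(\cdot,T_c)$ vanishes, and its orbits then form a torsor under $H^1(\cdot,T_c)$.

Since $T_c$ is anisotropic at $u$, Poitou--Tate duality gives two facts. A locally trivial class in $H^2(K,T_c)$ is trivial. And $H^1(K,T_c)\to\bigoplus_{w\ne u}H^1(K_w,T_c)$ is onto, with finite kernel. So every system of local classes away from $u$ comes from the same number of global classes, and that number depends only on $T_c$. The class at $u$ does not affect the orbital integral.
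\end{proof}

The same argument shows that every elliptic class over a local field is a norm, since anisotropic tori have trivial $H^2$.

Call a place $u$ \emph{auxiliary} if $G$ splits over $K_u$ and the residue field is large. Let $f_u^{EP}$ be the function of Lemma \ref{ep} for the trivial representation. By Casselman's theorem and strong approximation, the only local component of a cuspidal representation on which it has non-zero trace is the Steinberg representation $\mathrm{St}$.

\begin{lemma}\label{fu}
At an auxiliary place there is a function $f_u$, supported on elliptic elements and with orbital integrals constant on stable classes, that has the same trace as $f_u^{EP}$ on every irreducible representation with unramified semisimple parameter.
\end{lemma}
\begin{proof}
Let $T'$ run over the conjugacy classes of unramified elliptic maximal tori, with Weyl groups $W_{T'}$ and fixed vertices $x$. Let $f_{T'}$ be the probability measure on the elements of $G_x$ whose reduction lies in $T'$ and is strongly regular for $G$. Put $f_u=\sum|W_{T'}|^{-1}f_{T'}$. Its orbital integrals are stable by Weyl's integration formula, and it kills representations of positive depth.

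By Theorem \ref{eteve} it remains to consider unipotent $\pi$. Then $\tr\pi(f_{T'})$ is the multiplicity of the Deligne--Lusztig character $R_{T'}(1)$ in $\pi^{G_{x,0+}}$. In $\tr\pi(f_u^{EP})=\sum_\sigma(-1)^{\dim\sigma}\dim\pi^{G_\sigma}$, write each trivial character as $|W_\sigma|^{-1}\sum_wR_w(1)$. The coefficient of a class $w$ of the affine Weyl group is the orbifold Euler characteristic of its fixed space modulo its centralizer. This is $|W_{T'}|^{-1}$ for elliptic $w$ and $0$ otherwise.
\end{proof}

Fix a finite non-empty set of auxiliary places, again written $u$. Over an extension of $K$ we use all the places above it. For dense $\rho$ put
\[\cA_K(\rho)=\Hom_{G(K_u)}(\mathrm{St},\cA_{0,\rho}).\]

\begin{theorem}\label{bc}
Suppose that $u$ splits in $L$, that $\rho$ is dense, and that its semisimplification at $u$ is unramified. If $f$ is a transfer of $\tilde f$ at every place outside $u$, then
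\[\tr(f\mid\cA_K(\rho))=\tr(\tilde f\theta\mid\cA_L(\rho)).\]
Each side, for an arbitrary test function, depends only on its stable orbital integrals. In particular each side is invariant under $G_{ad}(K_w)$.
\end{theorem}
\begin{proof}
Complete $f$ by the function $f_u$ of Lemma \ref{fu}. Complete $\tilde f$ by $f_u$ at one place above each place of $u$, and by small idempotents at the others. At places split in $L$, transfer is convolution, and it maps the spherical Hecke algebra of $L$ onto that of $K$. By Lemma \ref{noneis} we can choose an element there that projects onto the $\rho$-part over both fields. Now apply Lemma \ref{geom} to $L/K$ and to $K/K$.
\end{proof}

Recall that the units of the spherical Hecke algebras match at places unramified in $L$ \cite{Kot}.

\subsection{Characters that vanish on the elliptic set}
Let $\Theta$ be a finite linear combination of supercuspidal characters of $G(F)$. We declare the irreducible characters orthonormal. By Schur orthogonality there is a combination $f_\Theta$ of matrix coefficients with $\tr\pi(f_\Theta)=\langle\pi,\Theta\rangle$ and
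\begin{equation}\label{hc}
\overline\Theta(\varphi)=\int_{G(F)}\int_{G(F)}f_\Theta(g^{-1}xg)\varphi(x)\,dx\,dg,
\end{equation}
where the outer integrand has compact support. Its orbital integrals are $\overline\Theta$ on elliptic elements and $0$ on the other regular elements.

\begin{proposition}\label{poisson}
If $\Theta$ vanishes on the elliptic set, then $\overline{\Wh}(\Theta)=0$.
\end{proposition}
\begin{proof}
Let $K$ be the rational function field over $\bF_q$, with $K_v=F$. By Theorem \ref{limit} and weak approximation, it suffices to show that $\Theta(t)=0$ for regular $t\in T(K)$. Choose $f^v\ge0$, non-zero at $t$, such that $\ch(t)$ is the only point of $\fc(K)$ in the image of the support of $f=f_\Theta\otimes f^v$. Choose a place $w$ where $G$ splits, $f_w$ is the unit and $t$ has regular reduction. Replace $f_w$ by the $n$-th power of the Iwahori--Hecke operator of $\varpi_w^\mu$, where $\mu$ is dominant and generic. Let $I(n)$ be the trace on cusp forms.

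For $n>0$, a $\gamma\in G(K)$ that meets the support is conjugate at $w$ into $\varpi_w^{n\mu}T(\cO_w)$, so it is regular. If $\gamma$ lay in a proper Levi subgroup, one of a fixed finite set of non-zero weights would be a rational character of its centralizer. For large $n$ this contradicts the product formula, since the supports at the other places are fixed. So only elliptic terms occur, and they vanish at $v$. Thus $I(n)=0$ for large $n$. The Iwahori--Hecke operator is invertible and acts on a finite-dimensional space, so $I(0)=0$.

Only the class of $t$ contributes to $I(0)$, because $H^1(K,T)=0$. The kernel has compact support on the diagonal. We may therefore restrict the integral to bundles whose Harder--Narasimhan polygon is bounded by a sufficiently regular $\lambda$. The proof of \eqref{extremal}, with degrees of line subbundles in place of norms, gives
\[I(0)=c\int_{T(\bA)\backslash G(\bA)}f(x^{-1}tx)\,P\bigl(\lambda-b(x_v)-b(x^v)\bigr)\,dx,\qquad c>0.\]

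Consider the polynomial $Y\mapsto\int_{T(F)\backslash G(F)}f_\Theta(g^{-1}tg)P(Y-b(g))\,dg$. The difference of $P$ in the variable $Y_\omega$ counts the points on one face. So it involves only the $b_{\omega'}$ with $\omega'$ in a closed chamber containing $\omega$. These are left invariant under the unipotent radical of the maximal parabolic subgroup of $\omega$. As $f_\Theta$ is a cusp form, the difference integrates to $0$, and the polynomial is constant. Truncating \eqref{hc} to $go\le\lambda$ shows that the constant is $\overline{\Theta(t)}$. Hence $I(0)$ is a positive multiple of $\overline{\Theta(t)}$.
\end{proof}

\section{Multiplicity one}\label{s:mult}

Under assumptions on $p$, the next theorem is due to Gaitsgory--Raskin \cite{GR}. We use their specialization method, but avoid singular supports in characteristic $p$.

\begin{theorem}\label{multone}
Let $G$ be split and let $\rho$ be dense and everywhere unramified. The space $M$ of everywhere unramified forms in $\cA_{0,\rho}$ has dimension at most $1$.
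\end{theorem}
\begin{proof}
Lift the curve $X_{\overline\bF_q}$ and the geometric local system $\sigma$ underlying $\rho$ to the Witt vectors. In this proof $\Bun_G$ refers to this family of curves. Let $Z_p$ be the $p$-primary part of the centre of $G$. Let $\Delta^\flat$ be the $!$-direct image of the constant sheaf under $\Bun_G\times BZ_p\to\Bun_G\times\Bun_G$. On the special fibre $Z_p$ is infinitesimal, so $\Delta^\flat=\Delta_!\overline{\mathbb Q}_\ell$ there. On the generic fibre it is a direct summand of that sheaf.

\emph{Step 1: $\Delta^\flat$ is universally locally acyclic.} We recall the argument of \cite[\S6]{GR}. The Drinfeld--Lafforgue--Vinberg compactification $\mathrm{VinBun}_G/T$ is proper over $\Bun_G\times\Bun_G$. The sheaf $\Delta^\flat$ is the direct image of a sheaf $\mathcal K$ on it. This $\mathcal K$ is the extension by zero of the local system given by the \'etale cover $T/Z_p\to T_{ad}$. We must show that its nearby cycles vanish on the boundary.

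A boundary point gives reductions of the two bundles to opposite parabolic subgroups, and a defect divisor. Choose complementary reductions that are transverse along this divisor and so negative that the forgetful maps are smooth. This lifts the point to a smooth chart, which is one of Schieder's local models \cite{Sch}. Factorization splits off the defect-free part of the divisor as a smooth factor. What remains is a point on the section of a local model, and $\mathbb G_m$ contracts that model onto its section. These constructions are defined over $\bZ$. Restriction of a monodromic sheaf to the section commutes with nearby cycles \cite{Ric}, and $\mathcal K$ restricts to $0$ there.

\emph{Step 2.} Let $\mathsf P_\sigma$ be Beilinson's projector onto Hecke eigensheaves with eigenvalue $\sigma$ \cite{AG1}. It is a colimit of Hecke functors integrated against local systems on powers of the curve. So it preserves colimits of universally locally acyclic sheaves. On an eigensheaf it is tensor product with the exterior algebra $\Lambda$ of $H^1(X_{\overline\bF_q},\Ad\sigma)^*$.

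Put $\mathcal P=\mathsf P_\sigma\Delta^\flat$. In characteristic $0$, the geometric Langlands equivalence \cite[\S2]{GR} identifies the category of $\sigma$-eigensheaves with that of vector spaces, with a constructible generator. Also $\mathsf P_\sigma\Delta_!\overline{\mathbb Q}_\ell$ is the unit of the duality between this category and that of the dual eigenvalue \cite{AG2}. So on the generic fibre $\mathcal P$ is an external product of constructible complexes. By Step 1 and the K\"unneth formula for nearby cycles, its special fibre is also such a product, say $\cF\boxtimes\cF'$.

Thus $\mathsf P_\sigma\mathcal G=\cF\otimes R\Gamma_c(\cF'\otimes\mathcal G)$ in characteristic $p$. Suppose that the product is non-zero, and let $y$ be a point with $\cF'_y\ne0$. Taking for $\mathcal G$ the eigensheaf $\cF\otimes\cF'_y$ shows that $R\Gamma_c(\cF'\otimes\cF)$ has total dimension $\dim\Lambda$. Frobenius invariance of $\cF\boxtimes\cF'$ gives $\mathrm{Fr}^*\cF\otimes\cF'_{\mathrm{Fr}\,y}\cong\cF\otimes\cF'_y$. Tensor with $\cF'$, take cohomology, and multiply the dimensions over the Frobenius orbit of $y$. In all cases we get
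\[\dim R\Gamma_c(\cF'\otimes\mathrm{Fr}^*\cF)\le\dim\Lambda.\]

\emph{Step 3.} Restricting a Hecke translate of $\Delta_!\overline{\mathbb Q}_\ell$ to the graph of Frobenius computes the cohomology of shtukas. This cohomology is ind-lisse \cite{Xue2}. It follows formally \cite{AG1,AG3} that it defines a continuous functional on quasi-coherent sheaves on the stack of local systems with restricted variation. Its value on the structure sheaf is $C_c(\Bun_G(\bF_q))$, with the excursion action. Its value on the skyscraper at $\sigma$ is $R\Gamma_c(\cF'\otimes\mathrm{Fr}^*\cF)$.

The component of $\sigma$ is a smooth formal scheme, so the skyscraper is a Koszul complex. By Lemma \ref{noneis}, $M$ is a direct summand of $C_c(\Bun_G(\bF_q))$, and it is killed by the ideal of $\sigma$. So $M\otimes\Lambda$ is a direct summand of $R\Gamma_c(\cF'\otimes\mathrm{Fr}^*\cF)$, and $\dim M\le1$.
\end{proof}

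\section{Globalization}\label{s:glob}

\subsection{Dense globalizations}
Up to conjugacy, only finitely many proper reductive subgroups of $\hG$ contain a regular unipotent element. They are connected and of smaller rank. So their images lie in a proper closed subset $Z$ of $\hG/\!/\hG$.

\begin{lemma}\label{globalize}
Let $u,u'\ne v$ be distinct auxiliary places.
\begin{enumerate}
\item A cuspidal $\Pi$ has dense parameter if its parameter is irreducible, $\Pi_u=\mathrm{St}$, and the Frobenius class at $u'$ is not in $Z$.
\item Every supercuspidal representation of $G(K_v)$ occurs in $\cA_K(\rho)$ for some dense $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By purity the monodromy at $u$ is regular unipotent.

(2) At a further place choose a supercuspidal representation with irreducible parameter. Form Poincar\'e series from matrix coefficients at this place and at $v$, an arbitrary function at $u$ and $u'$, and a shrinking level at one more place. On any given compact subset of $G(K_u)\times G(K_{u'})$, their matrix coefficients are eventually those of the regular representation. So every tempered representation of this group is a limit of local components of cuspidal representations with the two chosen supercuspidal components.

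We can thus arrange that the class at $u'$ avoids $Z$, and that $\Pi_u$ is Iwahori-spherical with cuspidal support close to that of $\mathrm{St}$. By purity, the Frobenius weights at $u$ are those of the monodromy operator. They lie in a discrete set, so the monodromy is regular and the cuspidal support is exactly that of $\mathrm{St}$. Unitarity and cuspidality give $\Pi_u=\mathrm{St}$.
\end{proof}

\subsection{Patching}
In this subsection $G$ is split, and $\ell$ is large in terms of $G$ and the constant field of $K$. In particular $G(K)$ has no element of order $\ell$. Let $\cO$ be a large enough $\ell$-adic coefficient ring, with maximal ideal $\mathfrak l$. Let $\bar\rho$ be large and unramified outside a finite non-empty set $\Sigma$. For a smooth representation $\Lambda$ of $\prod_{w\in\Sigma}G(\cO_w)$ on a finite $\cO$-module, let $M(\Lambda)$ be the module of compactly supported $\Lambda$-valued forms, unramified outside $\Sigma$ and localized at $\bar\rho$. Let $R_w$ be the local lifting ring. It is a flat complete intersection of relative dimension $\dim\hG$ \cite[VIII.1]{FS}.

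\begin{proposition}\label{patch}
There are a ring $R_\infty=(\widehat\otimes_{w\in\Sigma}R_w)[[x_1,\dots,x_g]]$, an ideal $\mathfrak a$ such that $R_\infty/\mathfrak a$ surjects onto the global deformation ring, and an exact functor $M_\infty$ to finite $R_\infty$-modules with $M_\infty(\Lambda)/\mathfrak a=M(\Lambda)$. If $\Lambda$ is torsion-free, $M_\infty(\Lambda)$ is maximal Cohen--Macaulay. The Hecke algebra of $\Lambda$ acts on it, and invariant functions of the local parameters act through the Bernstein centre.
\end{proposition}
\begin{proof}
This is the Taylor--Wiles construction of \cite[\S8]{BHKT}, with framings at $\Sigma$. By Lemma \ref{noneis}, $M(\Lambda)$ is a finite module of cusp forms, on which the deformation ring acts through excursion operators. The stabilizers have order prime to $\ell$. So $M$ is exact, and its analogue at a Taylor--Wiles level $Q$ is free over the diamond operators.

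The image of $\Gamma_{K(\zeta_\ell)}$ is abundant, so there are sets $Q$ of fixed size and arbitrarily high level that kill the dual Selmer group \cite[\S5]{BHKT}. By the Euler characteristic formula, the framed ring of level $Q$ is generated over $\widehat\otimes R_w$ by $g=|Q|\operatorname{rk}G$ elements. The patched module is finite free over a power series ring in $g+|\Sigma|\dim\hG$ variables, which has the same dimension as $R_\infty$. The last assertion holds at each finite level by \cite{GLa}.
\end{proof}

\begin{corollary}\label{pure}
A supercuspidal representation of a split reductive group over $F$ whose parameter is bounded has irreducible parameter.
\end{corollary}
\begin{proof}
We may assume $G$ simply connected. Globalize $\pi$ by Lemma \ref{globalize}. The residual parameter is large for infinitely many $\ell$: lift it to $\hG_{sc}$ over a finite extension and apply \cite[Proposition 6.6]{BHKT}. For suitable $\Lambda$, the $\pi$-isotypic part of $M_\infty(\Lambda)[1/\ell]$ is a non-zero direct summand. Its support contains a component of $\Spec R_\infty[1/\ell]$. So on some component of $\Spec R_v[1/\ell]$ the semisimplification is constantly $\tau=\mathcal L^{ss}(\pi)$.

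Since $\tau$ is bounded, the parameters with this semisimplification are its unramified twists by unipotent elements of $S_\tau$. They form finitely many orbits, so one orbit has dimension $\dim\hG$. Thus some unipotent element has finite centralizer in $S_\tau$, and $S_\tau$ is finite.
\end{proof}

Now suppose that $\bar\rho|_{\Gamma_{K_w}}$ is trivial and $q_w\equiv1\bmod\ell$ for all $w\in\Sigma$. A local lift is a pair $(\phi,\iota)$ with $\phi\iota\phi^{-1}=\iota^{q_w}$. Let $X_{St}\subset\Spec R_w$ be the flat closure of the locus where $\iota$ is unipotent and $\phi$ lies in the Frobenius class of the Steinberg parameter.

\begin{proposition}\label{ihara}
Suppose also that $\bar\rho$ is the reduction of the dense parameter of an everywhere unramified cusp form. Then the ring of deformations of type $X_{St}$ at $\Sigma$ is finite over $\cO$. For each such lift $\rho$, the forms in $\cA_{0,\rho}$ that are Iwahori-fixed at $\Sigma$ and unramified elsewhere span a line.
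\end{proposition}
\begin{proof}
We use the method of \cite{Tay}. We write the proof for one place; in general one takes products. Let $\vartheta$ be a strongly regular character of order $\ell$ of the finite torus. Let $\Lambda_\vartheta$ and $\Lambda_1$ be the principal series lattices of $\vartheta$ and $1$. Then $M_\infty(\Lambda_\vartheta)$ and $M_\infty(\Lambda_1)$ have the same reduction modulo $\mathfrak l$. They are supported on the loci $X_\vartheta$ and $X_1$ where $\iota$ has the invariants of $\vartheta$ and of $1$.

The generic fibres of $X_\vartheta$ and $X_{St}$ are smooth and geometrically connected. Indeed, on each of them one member of the pair is regular semisimple, and it determines a Borel subgroup containing both. This fibres the rigid generic fibre over the flag variety. In a fibre, that member ranges over a polydisc, and the logarithm of the other ranges over a disc in a vector space. So $M_\infty(\Lambda_\vartheta)$ has a constant rank $m$ on the generic fibre of $X_\vartheta$, and $M_\infty(\Lambda_1)$ has a constant rank $m_{St}$ on that of $X_{St}$.

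The special fibre of $X_{St}$ has a generic point at which $\iota$ is regular unipotent. Both $X_1$ and $X_\vartheta$ are smooth over $\cO$ there. Hence $m_{St}=m$.

The unramified locus is smooth, so $M_\infty(\cO)$ is free over it. Its rank is $1$, by hypothesis and Theorem \ref{multone}. At the generic point of its special fibre, $\phi$ is regular semisimple. There the Iwahori--Hecke algebra is a matrix algebra of size $|W|$, so $M_\infty(\Lambda_1)/\mathfrak l$ has length $|W|$. Also $X_\vartheta$ is finite flat of degree $|W|$ over the unramified locus there, so $M_\infty(\Lambda_\vartheta)/\mathfrak l$ has length $m|W|$. Hence $m_{St}=m=1$.

Thus $X_{St}$ lies in the support, which gives finiteness. A lift $\rho$ is dense \cite[Proposition 6.7]{BHKT} and has regular monodromy by purity. So it is a smooth point of $\Spec R_\infty[1/\ell]$, and the fibre of $M_\infty(\Lambda_1)$ at it is a line.
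\end{proof}

\subsection{Potential automorphy}

\begin{theorem}\label{potaut}
Let $\tau$ be an irreducible parameter of $G$ over $F$. There are a global field $K$ with $K_v=F$, a soluble Galois extension $L/K$ splitting $G$, an auxiliary place $u$ split in $L$, and a dense $\rho$ over $K$ with the following properties. We have $\rho|_{W_{K_v}}\sim\tau$. The restriction $\rho|_{\Gamma_L}$ is unramified outside $u$. The vectors of $\cA_L(\rho)$ that are unramified outside $u$ span a line.
\end{theorem}
\begin{proof}
The residual part of the argument is that of \cite[Proposition 5.1, Theorem 5.2]{BHT}. We give the choices in order, since $p$ is restricted there. The image of $\tau$ is finite. Choose a Galois extension $L_0/K_0$ with $K_{0,v}=F$ and a single place above $v$, through whose group $\Gamma$ the parameter $\tau$ factors. Arrange that its constant field $\bF_Q$ splits $G$, with $Q>2$. All later extensions are chosen so as to preserve this constant field and the images of the residual representations.

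For each simple factor of $\hG_{sc}$ with Coxeter number $h_i>2$, Zsigmondy's theorem gives a prime $t_i$ modulo which $Q$ has order $h_i$. It also gives a large prime $\ell_1$ modulo which the order of $Q$ is a large prime, hence prime to the $h_i$. These are the two choices for which \cite{BHT} uses its hypothesis on $p$.

As there, we obtain Coxeter parameters $\phi_i$ over $L_0$. They are abundant modulo $\ell_1$, and automorphic over every suitably disjoint extension over which they are unramified \cite[\S10]{BHKT}. We also obtain a curve $Y/\bF_Q$ with an unramified compatible system $\mathcal R$ of dense $\hG_{sc}$-parameters, which modulo a prime above $\ell_1$ is onto a group containing the images of the $\bar\phi_i$. Choose a large $\ell$ such that $\tau$ is defined over $\bZ_\ell$ and $\mathcal R$ has residual image $\hG_{sc}(\bF_\ell)$ at a prime above $\ell$.

By Moret-Bailly's theorem \cite{MB}, after an extension of $K_0$ split at $v$ there is a surjection $\Gamma_{K_0}\to\hG_{sc}(\bF_\ell)\rtimes\Gamma$ over $\Gamma$. We may take it to be the tautological section at $v$, and unramified over $L_0$. Compose it with $(g,\gamma)\mapsto g\bar\tau(\gamma)$ to get $\bar\rho$.

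Consider the cover of $Y_{L_0}$ on which $\mathcal R$ is identified with $\bar\rho$ modulo $\ell$, and with the $\bar\phi_i$ modulo $\ell_1$. It is geometrically connected. Apply Moret-Bailly's theorem to its restriction of scalars to $K_0$. We get a Galois extension $L/K_0$ containing $L_0$, over which the $\phi_i$ are unramified and the cover has a non-constant point. The pullback of $\mathcal R$ to $L$ is automorphic and everywhere unramified, by \cite[Corollary 8.21]{BHKT} and, for factors $\mathrm{SL}_2$, by Drinfeld's theorem. Restricting the form from $G_{ad}$ to $G$, we see that $\bar\rho|_{\Gamma_L}$ satisfies the hypothesis of Proposition \ref{ihara}.

Let $K$ be the decomposition field in $L$ of a place above $v$. Choose an auxiliary place $u$ of $K$ that splits in $L(\zeta_\ell)$ and in the field cut out by $\bar\rho$. Consider deformations of $\bar\rho|_{\Gamma_K}$ of type $X_{St}$ at $u$, on which inertia acts through a group of order prime to $\ell$ at the other places. Each local condition has relative dimension $\dim\hG$, so the deformation ring has dimension at least $1$. It is a quotient of the ring for $L$, because $H^0(L,\Ad\bar\rho)=0$. So it is finite, and has a point $\rho$ of characteristic $0$.

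At $v$ this lift is conjugate to $\tau$, since $H^1(F,\Ad\bar\tau)=0$. Proposition \ref{ihara} gives the rest; the components at $u$ are Steinberg, as in Lemma \ref{globalize}.
\end{proof}

\section{Hecke operators}\label{s:hecke}

\subsection{Irreducible parameters}
Let $\tau$ be irreducible. Let $\mathcal E_\tau$ be the vector space with orthonormal basis $\Pi_\tau$, and let $t_\xi$ be the operator induced on it by $T_\xi$. Following Fu \cite{Fu}, put
\[\mathsf e=|S_\tau|^{-1}\sum_{\xi\in\Irr S_\tau}\dim\xi\cdot t_\xi.\]
This is an orthogonal projector. It equals $t_V$ for any complex combination $V$ of representations of $\hG$ whose character is $1$ at the identity and $0$ on the rest of $S_\tau$.

\begin{proposition}\label{hkw}
Every element of $\mathsf e\,\mathcal E_\tau$ is constant on elliptic stable classes.
\end{proposition}
\begin{proof}
Let $\gamma$ be elliptic, with centralizer $T_\gamma$. For $\mu\in X_*(T_\gamma)$, let $\gamma_\mu$ be the stable conjugate whose invariant is the image of $\mu$ in $X_*(T_\gamma)_{\Gamma_F}=H^1(F,T_\gamma)$, with a suitable sign convention. We claim that
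\begin{equation}\label{eqhkw}
\Theta_{T_V\pi}(\gamma)=\sum_\mu\dim V[\mu]\cdot\Theta_\pi(\gamma_\mu).
\end{equation}
This suffices. Choose $V$ as above, vanishing also on the non-trivial elements of $\widehat T_\gamma^{\Gamma_F}$. The right side is then the stable average.

For $p$-adic $F$, \eqref{eqhkw} is due to Hansen--Kaletha--Weinstein \cite{HKW}, and we follow their proof. Its general part \cite[\S4]{HKW} concerns v-stacks over a perfectoid field $C$ of characteristic $p$ and does not involve $F$. To a universally locally acyclic complex with torsion coefficients, it attaches a characteristic class on the inertia stack, with these properties.
\begin{itemize}
\item On $[*/G(F)]$ the class is the trace distribution.
\item It commutes with proper direct image and with restriction to open substacks.
\item On a fibre product with $[Y/H]$ over $[*/H]$, where $H$ is a smooth group, the class of a tensor product is the product of the classes. At an isolated fixed point of $h\in H$, the class on $[Y/H]$ is the local term of $h$.
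\end{itemize}

Apply this to a lattice in $\pi$, reduced modulo $\ell^n$. The complex $i^*T_V\pi$ is the direct image, under the proper map $[\Gr_{\le V}/G(F)]\to[*/G(F)]$, of the Satake sheaf tensored with the pullback of $i_!\pi$. The fixed points of $\gamma$ in $\Gr$ are the points $\mu\in X_*(T_\gamma)$. At such a point the modified bundle has a reduction to an anisotropic torus. So it is semistable, hence trivial, and $\gamma$ acts on it as $\gamma_\mu$.

The fixed points therefore lie in the open substack where both bundles are trivial. Seen from the second bundle, this substack is open in $[*/G(F)]\times_{[*/L^+G]}[\Gr/L^+G]$, where $L^+G$ may be replaced by a quotient of finite type. The three properties now give \eqref{eqhkw}, with $\dim V[\mu]$ replaced by a local term of the Satake sheaf.

In mixed characteristic this local term needs a degeneration argument. Here it does not, since $\Gr$ is the analytification of the usual affine Grassmannian over $C$. The eigenvalues of $\gamma$ on the tangent space at the fixed point are values of roots, so none equals $1$. By \cite{Var}, the local term is the trace on the stalk. As $L^+T_\gamma$ is connected, this is the Euler characteristic of the stalk, which is $\dim V[\mu]$.
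\end{proof}

\begin{lemma}\label{adinv}
$G_{ad}(F)$ acts trivially on $\mathsf e\,\mathcal E_\tau$, provided the $T_\xi$ preserve cohomological degree on $\Pi_\tau$.
\end{lemma}
\begin{proof}
Call $\pi$ and $\pi'$ \emph{linked} if $\pi'$ occurs in some $T_V\pi$. The projector $\mathsf e$ has non-negative entries. So its image has a basis of positive vectors, one on each linkage class. It suffices to show that $G_{ad}(F)$ preserves each class.

Let $G'=(G\times T)/Z(G)$, so that $G'(F)\to G_{ad}(F)$ is onto. Let $\pi'$ be an irreducible representation of $G'(F)$ containing $\pi$, with parameter $\tau'$. Suppose that the class of $\pi$ is moved. Then there are a character $\chi\ne1$ of $G'(F)/G(F)$ and a non-zero function $\epsil$ on the conjugate classes that transforms by $\chi$. Multiplication by this function is an isomorphism $a:\pi'\to\pi'\otimes\chi$. By (H2), $T_V(a)\circ j=j\circ a$ for every $G(F)$-map $j:\pi'\to T_V\pi'$.

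The twist of $\tau'$ by $\chi$ is its conjugate by some $s\in S_\tau$ outside $\overline S_{\tau'}$. The group $S_\tau/\overline S_{\tau'}$ is abelian. Choose a character $\xi$ of it with $\xi(s)\ne1$, and a vector in some $V$ on which $S_\tau$ acts by $\xi$. This vector is a non-vanishing section of $V$ near $\tau'$, so it gives a split injection $j:\pi'\to T_V\pi'$. Translation by the parameter of $\chi$ multiplies the section by $\xi(s)^{\pm1}$. So (H3) gives $T_V(a)\circ j=\xi(s)^{\pm1}j\circ a$, a contradiction.
\end{proof}

\subsection{Parameters in a Levi subgroup}
Let $G$ be split over a local field $E$. Let $\phi$ be a parameter with finite image such that $S=S_\phi$ has a torus as identity component. Then $\phi$ is irreducible in the Levi subgroup $\widehat M=Z_{\hG}(S^\circ)$, whose centre is $S^\circ$. Put
\[\overline S=S/S^\circ,\qquad\overline S_M=(S\cap\widehat M)/S^\circ,\qquad W_\phi=\overline S/\overline S_M.\]
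Take $P=MN$ containing the opposite Borel subgroup, and write $I_P$ for normalized induction.

\begin{lemma}\label{eis}
Let $\xi$ be a representation of $\overline S$. After base change to $R$, we have $T_\xi I_P\sigma\cong I_PT_{\xi|\overline S_M}\sigma$ for representations $\sigma$ of $M(E)$ localized at $\phi$.
\end{lemma}
\begin{proof}
Let $\mathrm{Eis}$ be pullback and $!$-direct image along $\Bun_M\leftarrow\Bun_P\to\Bun_G$, in the sheaf theory of \cite{Sc}. On the trivial stratum it is unnormalized induction. By base change, $T_V\mathrm{Eis}$ is computed on the stack of modifications of a bundle equipped with a $P$-structure. The semi-infinite orbits stratify this stack by the components of the Hecke stack of $P$, indexed by $\mu\in X^*(S^\circ)$ \cite[VI.3]{FS}.

On the stratum $\mu$, integration along the orbit turns the Satake sheaf of $V$ into that of the weight space $V[\mu]$, up to a shift and a Tate twist \cite[VI.7, IX.7]{FS}. So $T_V\mathrm{Eis}$ has a finite filtration with pieces $\mathrm{Eis}\,T_{V[\mu]}$, shifted by an amount that vanishes for $\mu=0$. The Tate twist is absorbed by normalizing the induction. For a Borel subgroup, compare \cite[Theorem 6.1]{Ham}.

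The construction applies with any set of legs and commutes with fusion. So elementary maps preserve the filtration, and act on the pieces through their restrictions to $\widehat M$. Now apply the idempotent that defines $T_\xi$. As $\xi$ is trivial on $S^\circ$, only $\mu=0$ survives. By (H1), that piece lies on the trivial stratum of $\Bun_M$.
\end{proof}

\begin{proposition}\label{block}
Assume Theorem \ref{main} for $(M,\phi)$. Then there is a unique $\psi$-generic $\pi_1\in\Pi_\phi$, and $\xi\mapsto\pi_\xi=T_\xi\pi_1$ is a bijection $\Irr(\overline S)\to\Pi_\phi$. More precisely, let $P_1$ be the projective cover of $\pi_1$ among finitely generated representations completed at $\phi$. The spectral action on $P_1$ is an equivalence from finite $\overline S$-equivariant $\hO$-modules to this category.
\end{proposition}
\begin{proof}
Let $\sigma_\eta$, for $\eta\in\Irr\overline S_M$, be the packet of $M$. Put $Q_\eta=I_P(\sigma_\eta\otimes\hO)$, formed with the universal unramified twist. By Corollary \ref{pure} and Bernstein's theory, the $Q_\eta$ are projective generators of the completed category. By Lemma \ref{eis} and (H3), $T_\xi Q_\eta\cong Q_{\xi\otimes\eta}$. So $T_\xi$ preserves projectives.

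The group $W_\phi$ has representatives preserving the Whittaker datum of $M$, so $w\sigma_\eta\cong\sigma_{w\eta}$. By Rodier's heredity theorem, the only generic constituent of any $I_P\sigma_\eta$ is a constituent $\pi_1$ of $I_P\sigma_1$, of multiplicity one. Put $P_\xi=T_\xi P_1$. By adjunction,
\begin{equation}\label{mult}
\operatorname{rank}_{\hO}\Hom(P_\xi,Q_\eta)=\dim\Hom_{\overline S_M}(\xi,\eta).
\end{equation}

The sum $\mathcal H=\bigoplus_\xi\Hom(P_1,P_\xi)\otimes\xi^*$ is a finite torsion-free $\hO$-algebra. Over the fraction field of $R$, generic irreducibility of induced representations shows that $Q_1$ is a sum of $|W_\phi|$ copies of $P_1$. So $\Hom(P_1,P_\xi)$ has $R$-rank $\dim\xi^{\overline S_M}$, and $\mathcal H$ has $R$-rank $|W_\phi|$. This is also the rank of $\hO$, which is normal. Hence $\mathcal H=\hO$, and the spectral action on $P_1$ is fully faithful on projective modules.

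The $P_\xi$ are therefore the projective covers of distinct irreducible representations $\pi_\xi$. By \eqref{mult} and Clifford theory, the squares of their multiplicities in $I_P\sigma_\eta$ add up to the order of the stabilizer of $\eta$ in $W_\phi$. By Bruhat's bound this is at least $\dim\End(I_P\sigma_\eta)$. Since $I_P\sigma_\eta$ is unitary, it has no other constituents.
\end{proof}

\subsection{Local components of automorphic representations}

\begin{proposition}\label{eigen}
Let $\rho$ be dense, with $\rho|_{W_{K_v}}$ of semisimplification $\phi$.
\begin{enumerate}
\item If $\phi$ is irreducible, then $T_\xi\cA_{0,\rho}\cong\cA_{0,\rho}\otimes\xi$.
\item If $G$ is split over $K$ and $\phi$ is as in Proposition \ref{block}, then
\[\Hom(\pi_\xi,\cA_{0,\rho})\cong\Hom(\pi_1,\cA_{0,\rho})\otimes\xi^*.\]
\end{enumerate}
The isomorphisms are $G(\bA^v)$-equivariant, and canonical once $\rho|_{W_{K_v}}$ is identified with $\phi$.
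\end{proposition}
\begin{proof}
In both cases $\rho|_{W_{K_v}}$ is semisimple, by the description of $\mathrm{Par}$ in \S\ref{ss:hecke}. Fix a level away from $v$. Li-Huerta \cite[Theorem E]{LH26} constructs a sheaf $\cF$ on the local $\Bun_G$ such that $H^*(i^*T_V\cF)$ is the compactly supported cohomology $H_V^*$ of global shtukas with infinite level at $v$. This identification is natural in $V$ and in the set of legs, and equivariant for the local Weil groups.

At finite level, $H_V^*$ is finitely generated over a Hecke algebra when $G$ is split \cite{Xue1}. In case (1) its $\phi$-part is finite-dimensional, by (H1).

As in \cite{LZ}, $\bigoplus_VH_V^*\otimes V^*$ is an equivariant sheaf on the affine scheme of global parameters, on which Hecke operators act as invariant functions. Let $\fm$ be the Hecke ideal of $\rho$. On the finite-dimensional space $H_V^*/\fm$, the only character of the excursion algebra is that of $\rho$. So by Nakayama's lemma, an invariant function that is non-zero at $\rho$ acts invertibly on $(H_V^*)_\fm$.

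The orbit of $\rho$ is closed and free. So, after inverting such a function, the scheme of parameters is a $\hG$-torsor over its quotient, and the sheaf is pulled back from its invariants. By Lemma \ref{noneis} these localize to $\cA_{0,\rho}$, in degree $0$. Thus $(H_V^*)_\fm=\cA_{0,\rho}\otimes V$, compatibly with elementary maps. Applying idempotents,
\[H^*(i^*T_\xi\cF)_\fm=\cA_{0,\rho}\otimes\xi.\]
In case (1), the $\phi$-part of $\cF$ lies on the open stratum, and we are done. In case (2), use $\Hom(P_\xi,\cF)=\Hom(P_1,T_{\xi^*}\cF)$ and the semisimplicity of $\cA_{0,\rho}$.
\end{proof}

\section{Descent arguments}\label{s:descent}

\subsection{Existence}

\begin{proposition}\label{exist}
If $\tau$ is irreducible, then $\Pi_\tau$ has a generic member.
\end{proposition}
\begin{proof}
Take the data of Theorem \ref{potaut}, and a tower $K=K_0\subset\dots\subset K_n=L$ of cyclic extensions of prime degree. Let $\Sigma$ be a finite set of places, not containing $u$, that contains $v$ and all other places where $\rho$ or $L/K$ ramifies. Let $V_j$ be the space of vectors of $\cA_{K_j}(\rho)$ unramified outside $\Sigma$ and $u$. We show by descending induction that $V_j$ has finite length over $G(K_{j,\Sigma})$, and that $\dim\Wh_\psi V_j=1$ for every generic $\psi$.

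Over $L$, the local parameters at $\Sigma$ are unramified and bounded. By Corollary \ref{pure}, all constituents of $V_n$ lie in one unitary unramified principal series $I$. Such a series is irreducible for the adjoint group \cite{Keys}, so $G_{ad}(L_\Sigma)$ permutes the constituents of $I$ transitively. By the invariance in Theorem \ref{bc}, $V_n$ is a multiple of $I$. Its spherical vectors span a line, so $V_n\cong I$.

Assume the claim for $V_{j+1}$. By Theorem \ref{bc} and Lemmas \ref{nu} and \ref{depth}, applied at each place above $\Sigma$, $V_j$ has finite length. Theorems \ref{bc} and \ref{limit} then give $\overline{\Wh}(V_j)=\overline{\Wh}(V_{j+1})$, where the right side is twisted by $\theta$. Both characters are invariant under $G_{ad}(K_{j,\Sigma})$, so the averages are redundant:
\[\dim\Wh_\psi V_j=\tr(\theta\mid\Wh_\psi V_{j+1}).\]
The right side is a root of unity and the left side is a non-negative integer. So both equal $1$. For $j=0$, take the component at $v$ of the generic constituent.
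\end{proof}

\subsection{Reduction to simply connected groups}

\begin{lemma}\label{reduce}
Let $G$ be unramified reductive, and let $\bar\tau$ be the parameter of $G_{sc}$ induced by $\tau$. Theorem \ref{main} for $\bar\tau$ implies it for $\tau$.
\end{lemma}
\begin{proof}
The characters of $G(F)$ trivial on $G_{sc}(F)$ form the group $H^1(W_F,Z(\hG))$. It acts transitively on the lifts of $\bar\tau$, and the stabilizer $X(\tau)$ has order $[S_{\bar\tau}:\overline S_\tau]$.

An irreducible representation of $G(F)$ restricts to a finite sum on $G_{sc}(F)$ \cite{Sil}. The $\psi$-generic ones whose parameter lifts $\bar\tau$ are those containing $\pi_{\bar\tau}$. They form a single orbit under twisting. So one of them, say $\pi$, has parameter $\tau$, and its stabilizer $X(\pi)$ lies in $X(\tau)$. By uniqueness of Whittaker models, $\pi$ restricts to a sum of $|X(\pi)|$ distinct conjugates of $\pi_{\bar\tau}$.

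Write $\mathsf e=t_V$ as in \S\ref{s:hecke}, for the parameter $\bar\tau$. We compute $\dim\Wh_\psi(t_V\pi)$ on $G_{sc}$, using (H2) and Lemma \ref{adinv}, and also on $G$:
\[\frac{|X(\pi)|}{|S_{\bar\tau}|}=\frac1{|\overline S_\tau|}\sum_{\xi\in\Irr\overline S_\tau}\dim\xi\cdot\dim\Wh_\psi(T_\xi\pi).\]
All $T_\xi\pi$ lie in degree $0$, by (H2). The left side is at most $|\overline S_\tau|^{-1}$, which is the term $\xi=1$ on the right. So $X(\pi)=X(\tau)$, which proves uniqueness, and $T_\xi\pi$ is not generic for $\xi\ne1$.

By adjunction, the $T_\xi\pi$ are then irreducible and distinct. For any $\pi'\in\Pi_\tau$, (H2) shows that some $T_\xi\pi'$ is generic. It thus contains $\pi$, and $\pi'\cong T_{\xi^*}\pi$.
\end{proof}

\subsection{Deduction of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reduce} we may take $G$ simply connected and non-trivial. We argue by induction on the pair $(|\tau(I_F)|,|\tau(W_F)|)$, ordered lexicographically, for all $F$ and $G$ at once.

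\emph{Step 1: the extension.} If $\tau(I_F)\ne\tau(W_F)$, let $E/F$ be unramified of degree $[\tau(W_F):\tau(I_F)]$. Otherwise $G$ is split, and the soluble group $\tau(W_F)$ has a character of prime order $d$. Multiply it by an unramified character of order $d$, and let $E$ be the field cut out by the product. Then $E/F$ is totally ramified, $\tau(W_E)=\tau(W_F)$, and $\tau(I_E)\ne\tau(I_F)$.

In both cases $G$ splits over $E$, and $\phi=\tau|_{W_E}$ precedes $\tau$ in our order. Through $\tau$, the generator $\theta$ acts on $S=S_\phi$ with finite fixed group $S_\tau$. So $S^\circ$ is a torus. By induction and Lemma \ref{reduce}, Proposition \ref{block} applies to $\phi$ and $\psi\Tr$.

Let $\theta$ act on $\pi_1$ so as to act trivially on $\Wh_\psi\pi_1$, and lift this action to $P_1$. Since $\theta$ is an automorphism of $\mathrm{Res}_{E/F}G$, the equivalence of Proposition \ref{block} is $\theta$-equivariant by transport of structure. Let $\widetilde\Pi$ be the $\theta$-representation corresponding to the regular representation of $\overline S$, and let $\widetilde\Theta$ be its twisted character. Then $\tr(\theta\mid\Wh_\psi\widetilde\Pi)=1$. The Koszul resolution gives
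\begin{align*}
\sum_j(-1)^j\tr(\theta\mid\Ext^j(\widetilde\Pi,\widetilde\Pi))
&=\frac1{|\overline S|}\sum_{s\in\overline S}\bigl|\tr(s\theta\mid\mathbb C[\overline S])\bigr|^2\det(1-s\theta\mid\mathrm{Lie}\,S)\\
&=|\overline S^\theta|\det(1-\theta\mid\mathrm{Lie}\,S)=|S_\tau|.
\end{align*}
The last equality holds because $1-\theta$ is an isogeny of $S^\circ$ whose degree is that determinant.

\emph{Step 2: the character $\Theta_\tau$.} Choose a cyclic extension $L/K$ of the same degree, splitting $G$, with $L_v/K_v=E/F$. Choose auxiliary places $u,u'$ split in $L$. Let $\rho$ be dense, with $\rho|_{W_{K_v}}=\tau$ and $\cA_K(\rho)\ne0$. Let $f^v$ be a transfer of $\tilde f^v$.

The canonical isomorphism of Proposition \ref{eigen}(2) over $L$ is $\theta$-equivariant. Here $\theta$ acts on $\xi$ through the extension $\rho$ of $\rho|_{\Gamma_L}$, that is, through $\tau$. So the twisted trace of $\tilde f_v\otimes\tilde f^v$ on $\cA_L(\rho)$ is $c\,\widetilde\Theta(\tilde f_v)$, with $c$ independent of $\tilde f_v$. By Theorem \ref{bc} and Lemmas \ref{nu} and \ref{depth}, $\cA_K(\rho)$ has bounded depth at $v$. Hence $f_v\mapsto\tr(f_v\otimes f^v\mid\cA_K(\rho))$ is an element $\Theta$ of $\mathcal E_\tau$, and
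\begin{equation}\label{shintani}
\Theta(f_v)=c\,\widetilde\Theta(\tilde f_v)\quad\text{whenever $f_v$ is a transfer of $\tilde f_v$.}
\end{equation}

This relation persists on the span of all such $\Theta$, as $\rho$ and $f^v$ vary. If $c=0$, then $\Theta$ vanishes on the elliptic set, since elliptic classes are norms. Then $f_\Theta$ is a transfer of $0$, so $\langle\Theta,\Theta\rangle=0$. The span therefore has dimension at most $1$.

By Lemmas \ref{globalize} and \ref{nu}, every member of $\Pi_\tau$ occurs in one of these $\Theta$. Moreover $\Pi_\tau\ne\emptyset$ by Proposition \ref{exist}. So the span is a line. Let $\Theta_\tau$ be its element with $c=1$. It has the following properties.
\begin{itemize}
\item[(a)] Every member of $\Pi_\tau$ occurs in $\Theta_\tau$. In particular $\Pi_\tau$ is finite.
\item[(b)] The $T_\xi$ preserve degree on $\Pi_\tau$, and $\mathsf e\,\Theta_\tau=\Theta_\tau$. This is Proposition \ref{eigen}(1).
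\item[(c)] $\langle\Theta_\tau,\mathsf w\rangle=1$, where $\mathsf w$ is the sum of the $\psi$-generic members of $\Pi_\tau$. This follows from \eqref{shintani} and Theorem \ref{limit}, since both characters are $G_{ad}(F)$-invariant by Theorem \ref{bc}.
\item[(d)] $\langle\Theta_\tau,\Theta_\tau\rangle=|S_\tau|$. Indeed, by \eqref{shintani} and Lemma \ref{ep}, $f_{\Theta_\tau}$ is a transfer of $\tilde f_{\widetilde\Pi}$. Apply \eqref{shintani} to this pair and use Step 1.
\end{itemize}

\emph{Step 3: $\mathsf e\mathsf w$ is proportional to $\Theta_\tau$.} Let $\Theta\in\mathsf e\,\mathcal E_\tau$ be orthogonal to $\Theta_\tau$. We claim that $\Theta$ vanishes on the elliptic set. If not, Proposition \ref{hkw} shows that $f_\Theta$ has a non-zero stable orbital integral.

Take $f_\Theta$ at $v$ and $f_u^{EP}$ at $u$. At $u'$ take a non-zero spherical function whose Satake transform vanishes on $Z$. By weak approximation there is $\delta\in G(L)$ such that all three functions have non-zero stable orbital integral at $c_0=\ch N\delta$, and $c_0$ is elliptic at one more place. At the remaining places choose transfers, almost all equal to the unit, with $SO_{c_0}\ne0$. Shrink the support at the extra place until only $c_0$ contributes. By Lemma \ref{geom}, the trace on cusp forms is non-zero.

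By Lemma \ref{globalize}(1), every contributing parameter is dense. By Step 2, its contribution is a multiple of $\langle\Theta_\tau,\Theta\rangle=0$. This contradiction proves the claim.

Proposition \ref{poisson} now gives $\overline{\Wh}(\Theta)=0$. By (b) and Lemma \ref{adinv}, this says that $\langle\Theta,\mathsf w\rangle=0$. So $\mathsf e\mathsf w$ is a multiple of $\Theta_\tau$, and (c) and (d) give $\mathsf e\mathsf w=\Theta_\tau/|S_\tau|$.

\emph{Step 4.} Pairing this equality with $\mathsf w$ gives
\[\sum_{\xi\in\Irr S_\tau}\dim\xi\cdot\langle t_\xi\mathsf w,\mathsf w\rangle=1.\]
All terms are non-negative integers, and the term $\xi=1$ is the number of generic members. So $\mathsf w$ is a single representation $\pi_\tau$, and $\langle t_\xi\pi_\tau,\pi_\tau\rangle=0$ for $\xi\ne1$. Hence
\[\langle t_\xi\pi_\tau,t_{\xi'}\pi_\tau\rangle=\dim\Hom_{S_\tau}(\xi',\xi),\]
so the $T_\xi\pi_\tau$ are irreducible and distinct. Finally $\Theta_\tau=\sum_\xi\dim\xi\cdot T_\xi\pi_\tau$, so by (a) they exhaust $\Pi_\tau$.
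\end{proof}

\section{Applications}

\begin{corollary}
Let $G$ be unramified reductive over $F$.
\begin{enumerate}
\item Every semisimple parameter is the parameter of a $\psi$-generic irreducible representation.
\item If $G$ is simply connected and $\tau$ is irreducible, the character $\sum_\xi\dim\xi\cdot\Theta_{T_\xi\pi_\tau}$ is a stable distribution.
\item If $G$ is semisimple and $\tau$ is irreducible, then $\xi\mapsto T_\xi\pi_\tau$ gives, up to shifts, a bijection from $\Irr(S_\tau)$ to the union of the fibres over $\tau$ for the inner forms $G_b$, with $b$ basic.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The parameter is irreducible in some Levi subgroup. Apply Theorem \ref{main} there, and take the generic constituent of the induced representation.

(2) This character is $\Theta_\tau$, which is stable by Theorem \ref{bc}.

(3) Compact sheaves with parameter $\tau$ are sums of shifts of supercuspidal representations on basic strata \cite[X.2]{FS}. By adjunction and Theorem \ref{main}, the $T_\xi\pi_\tau$ are simple and distinct. Every simple object has a non-zero Hecke translate on the trivial stratum, as in Hansen's appendix to \cite{BHT}. So by adjunction it occurs in some $T_\xi\pi_\tau$.
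\end{proof}

\end{document}
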